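# The hydrodynamic limit of noncooperative kinetically constrained lattice gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hydrodynamic limit for every noncooperative kinetically constrained lattice gas, in every dimension and for every measurable initial profile with values in $[0,1]$. We do not assume the gradient condition, and we do not soften the constraint. Local equilibrium holds at every fixed time, outside an event whose probability is exponentially small in the volume. A special case is the derivation of the porous medium equation with free boundary from the unperturbed Gonçalves–Landim–Toninelli model. The main new step shows that local states without mobile clusters are never created.

## 1. Introduction

### 1.1 The result

Let $\Omega=\{0,1\}^{\mathbb Z^d}$, $(\tau_x\eta)_y=\eta_{x+y}$ and $\tau_xf=f\circ\tau_x$. Write $\eta^{xy}$ for $\eta$ with the values at $x,y$ exchanged, and $\nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta)$.

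Fix a finite set $\mathcal E\subset\mathbb Z^d\setminus\{0\}$ and, for $e\in\mathcal E$, a local function $c_e\ge0$ with $c_e(\eta^{0e})=c_e(\eta)$. A *bond* is a pair $b=(x,e)$. We put $c_b=\tau_xc_e$, $\eta^b=\eta^{x,x+e}$, $\nabla_b=\nabla_{x,x+e}$, and identify $e$ with $(0,e)$. The generator
$$\mathcal L=\sum_bc_b\nabla_b$$
is reversible for every Bernoulli measure $\nu_r$. The exchange $\eta\to\eta^b$ is *allowed* if $c_b(\eta)>0$. We write $\eta\leftrightarrow\eta'$ if finitely many allowed exchanges lead from $\eta$ to $\eta'$. Our only further assumption is:

> **(NC)** There is a finite $K\subset\mathbb Z^d$ such that $\eta\leftrightarrow\eta^{xy}$ whenever $\eta\equiv1$ on $K$ and $x,y\notin K$.

Every noncooperative model in the sense of [S1] satisfies (NC), after interchanging particles and holes (Section 2.1).

For $0<r<1$ let $\chi(r)=r(1-r)$. The Green–Kubo diffusion matrix is the symmetric matrix given by
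$$\xi\cdot D(r)\xi=\frac1{2\chi(r)}\inf_{f\text{ local}}\sum_{e}\nu_r\Big[c_e\Big((\xi\cdot e)(\eta_0-\eta_e)+\sum_x\nabla_e\tau_xf\Big)^2\Big].\tag{1.1}$$
It is Borel in $r$, and it is bounded (take $f=0$). Its values at $0$ and $1$ play no role. Fix $T>0$ and consider
$$\partial_t\rho=\operatorname{div}(D(\rho)\nabla\rho)\quad\text{on }(0,T)\times\mathbb T^d,\qquad\rho(0,\cdot)=\rho_0.\tag{1.2}$$
A *solution* is a $[0,1]$-valued function $\rho$, weakly continuous in $t\in[0,T]$, with the following properties.

* $\rho\vee\delta\in L^2_tH^1_u$ for all $\delta>0$. This defines $\nabla\rho$ on $\{\rho>0\}$, and we put $\nabla\rho=0$ elsewhere.
* $\nabla\rho\cdot D(\rho)\nabla\rho$ is integrable, and (1.2) holds in distributions.

**Theorem 1.** *Assume (NC), and let $\rho_0:\mathbb T^d\to[0,1]$ be measurable. Then (1.2) has exactly one solution $\rho$.*

*Let $\nu^N$ be product measures on $\{0,1\}^{(\mathbb Z/N\mathbb Z)^d}$ whose profiles $u\mapsto\nu^N(\eta_{\lfloor Nu\rfloor})$ converge to $\rho_0$ in $L^1$. Let $P^N$ be the law of the process $\eta(t)$ with generator $N^2\mathcal L$ started from $\nu^N$. For every $t\in[0,T]$, continuous $G$, local $\varphi$ and $\delta>0$,*
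$$\limsup_{N\to\infty}\frac1{N^d}\log P^N\bigg(\Big|\frac1{N^d}\sum_xG(\tfrac xN)\,\tau_x\varphi(\eta(t))-\int G(u)\,\nu_{\rho(t,u)}(\varphi)\,du\Big|>\delta\bigg)<0.\tag{1.3}$$
*The probability of this event also tends to zero for any initial laws of relative entropy $o(N^d)$ with respect to $\nu^N$.*

**Corollary 2.** *Let $m\ge2$ be an integer, let $\mathcal E$ be the standard basis of $\mathbb Z^d$, and take the porous medium rates*
$$c_e(\eta)=\sum_{i=1-m}^{0}\ \prod_{\substack{i\le j\le i+m\\ j\ne0,1}}\eta_{je}.$$
*Then (1.3) holds for every measurable $\rho_0:\mathbb T^d\to[0,1]$, with $\rho$ the weak solution of $\partial_t\rho=\Delta\rho^m$.*

Indeed, a filled cube of side $m$ is a mobile cluster. The current $c_e(\eta_0-\eta_e)$ has the form $h_e-\tau_eh_e$ with $h_e$ local [GLT, BCSS]. So the cross term in (1.1) vanishes and $D(r)=mr^{m-1}\mathrm{Id}$.

### 1.2 Previous results

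* Gonçalves, Landim and Toninelli [GLT] proved the hydrodynamic limit for the porous medium rates when $\rho_0$ is $C^{2+\epsilon}$ and bounded away from $0$ and $1$. For other profiles they added weak unconstrained exchanges to the dynamics. They proposed non-gradient noncooperative models as the next problem. For further gradient models see [N] and its references.
* Blondel, Cancès, Sasada and Simon [BCSS] stated convergence for the unperturbed porous medium rates in $d=1$, assuming that $\rho_0^{m-1}$ is Lipschitz and $\{\rho_0>0\}$ has finitely many components. Their preprint carries a notice that a step is missing and the proof fails.
* Varadhan's non-gradient method [V] gives the hydrodynamic limit for rates bounded away from zero [FUY, VY]. A quantitative version is in [FGW].
* Shapira [S1] proved $D>0$ for all noncooperative models. He notes that convergence was known for only one example and that "a general proof seems to be very difficult". In [S2] he obtained a hydrodynamic limit for the Kob–Andersen model with a softened constraint.

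Theorem 1 settles the noncooperative problem, and Corollary 2 contains the statement of [BCSS]. To my knowledge, the theorem is new even for the Bertini–Toninelli model [BT], $c_1=\max(\eta_{-1},\eta_2)$, with a smooth profile in $(0,1)$.

Some condition on the initial law is necessary, because blocked configurations can approximate nonconstant profiles. Cooperative models, such as the Kob–Andersen model on $\mathbb Z^d$, are not covered.

### 1.3 The method

The obstacle is the existence of many local equilibria without mobile clusters. They need not be motionless. For $m=d=2$, a configuration supported on every third row carries horizontal current forever. We do not classify these states. We show instead that they never appear.

1. We condition on the macroscopic behaviour, at probability cost $e^{-o(N^d)}$, so that all limits are deterministic.
2. At almost every space-time point, the local state is either Bernoulli or has no cluster. The density of clusters lies in $L^2_tH^1_u$.
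3. The entropy per site in a cube of side $\varepsilon$ needs a time of order $\varepsilon^2$ to drop by a fixed amount. But cubes of intermediate entropy occupy space-time volume $o(\varepsilon^2)$. So no mass leaves the Bernoulli phase.

Localized entropy estimates go back to Holley–Stroock [HS] and Fritz [F]; see [B] for their use in this setting. The limit in Section 5 is modelled on two-scale convergence [A]. Section 3 adapts Varadhan's theorem on closed forms [V, KL] to degenerate rates. Section 8 follows ideas of Alt–Luckhaus [AL] and Chen–Perthame [CP].

**Notation.** For $b=(x,e)$ let $S_b=x+S_e$, where the finite set $S_e$ contains $0$, $e$ and the sites on which $c_e$ depends. For a law $\mu$ on the configurations of a finite set containing $S_b$, put
$$I_b(\mu)=\sum_\eta c_b(\eta)\Big(\sqrt{\mu(\eta^b)}-\sqrt{\mu(\eta)}\Big)^2.$$
By Cauchy–Schwarz, $I_b$ decreases on passing to a marginal, and
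$$\sum_\eta c_b(\eta)|\mu(\eta^b)-\mu(\eta)|\le CI_b(\mu)^{1/2},\qquad\mu(c_b\nabla_b\psi)^2\le2I_b(\mu)\,\mu\big[c_b\big(\psi(\eta)^2+\psi(\eta^b)^2\big)\big].\tag{1.4}$$
Since the rates are local, their nonzero values are bounded above and below.

## 2. Moving with a cluster

### 2.1 Mobile clusters imply (NC)

With particles and holes interchanged, a mobile cluster in [S1] is a finite set $\mathcal C$ with the following properties, for some $l$. Suppose $z+\mathcal C$ is filled and $v$ is a unit lattice vector. Then a fixed sequence of allowed exchanges inside $z+[-l,l]^d$ translates the cluster by $v$. Another fixed sequence has the net effect of transposing $z+lv$ and $z+(l+1)v$.

Call $x,y\notin\mathcal C$ equivalent if $\eta\leftrightarrow\eta^{xy}$ for all $\eta$ filled on $\mathcal C$. This is an equivalence relation. Let $x,x+v$ be far from the origin, with $v$ pointing outwards if $d=1$. Drive the cluster to $x-lv$ without touching these two sites, transpose them, and retrace the drive. This shows that they are equivalent. For $d\ge2$, (NC) follows with $K$ a large cube.

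For $d=1$ it remains to join the two half-lines. Drive the cluster very far to the right. By counting, the content of some distant positive site ends far to the left of the cluster. There it can be exchanged with a distant negative site. Then retrace the drive.

### 2.2 Long exchanges

Enlarging $K$ preserves (NC). From now on $K$ is a cube centred at $0$ that contains two translates $K_1,K_2$ of the original set at distance at least $2$. Put
$$k=|K|,\qquad M_z=\{\eta:\eta\equiv1\text{ on }z+K\}.$$
Let $Q$ and $Q^+$ be $K$ enlarged by one and by two layers. A *local move at $z$* is a permutation of one of two kinds.

* A *shift* by a unit vector $v$ translates the contents of $z+Q$ by $v$, and translates the layer in front of $z+Q$ to the vacated layer behind.
* A *swap* transposes two sites of $z+(Q^+\setminus K)$.

**Lemma 2.1.** *(a) There is $R$ such that each local move at $z$ can be carried out on every $\eta\in M_z$ by at most $R$ allowed exchanges with $S_b\subset z+[-R,R]^d$. These exchanges depend only on the restriction of $\eta$ to that cube.*

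*(b) Let $x,y\notin z+K$, and let $\Gamma$ be a nearest-neighbour path that starts at $z$ and visits $x$ and $y$. The transposition of $x$ and $y$ is a product of local moves at vertices of $\Gamma$, at most $C$ per visit, chosen independently of $\eta$. If $\eta\in M_z$, each move at a vertex $z'$ acts on a configuration in $M_{z'}$.*

*Proof.* (a) Take $z=0$. Swaps are possible by (NC). For a shift, first use the filled set $K_1$ to fill $K_2+v$ by permuting sites outside $K_1$. The result and the target are both filled on $K_2+v$. Hence they differ by finitely many transpositions outside $K_2+v$, and these are possible. A sequence of exchanges that works for $\eta$ works on a cylinder neighbourhood of $\eta$. Compactness of $M_0$ gives $R$.

(b) Mark the contents of $x$ and $y$, and shift the box along $\Gamma$. Before each shift, swap any mark in the front layer with an unmarked site of the current copy of $Q\setminus K$. Marks outside the box do not move, and marks inside it travel with it. So at the end both marks are inside. Swap them, and undo all the earlier moves. ∎

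In (a), a given allowed exchange is used by a bounded number of starting configurations. So (b) and (1.4) give, for every law $\mu$ on a large torus,
$$\sum_{\eta\in M_z}|\mu(\eta^{xy})-\mu(\eta)|\le C\sum_{z'\in\Gamma}\ \sum_{b:\,S_b\subset z'+[-R,R]^d}I_b(\mu)^{1/2}.\tag{2.1}$$

Let $\mathbf 1_\zeta$ be the indicator of a configuration $\zeta$ on a finite set containing $S_b$. If $c_b(\zeta)>0$, then
$$\mathbf 1_{\zeta^b}-\mathbf 1_\zeta=c_b\nabla_b\big(\mathbf 1_\zeta/c_b(\zeta)\big).\tag{2.2}$$
The shift by $v$ maps $M_0$ bijectively onto $M_v$. Summing (2.2) along the paths in (a) gives finitely many local functions $\varphi_b^v$ such that
$$\mathbf 1_{M_v}-\mathbf 1_{M_0}=\sum_bc_b\nabla_b\varphi^v_b.\tag{2.3}$$

## 3. Closed forms for degenerate rates

Fix $0<r<1$. Norms and expectations in this section refer to $\nu=\nu_r$.

A *form* is a family $F=(F_e)_{e\in\mathcal E}$ in $L^2(\nu)$ with $F_e(\eta^{0e})=-F_e(\eta)$ and $F_e=0$ on $\{c_e=0\}$. Put $F_{(x,e)}=\tau_xF_e$ and
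$$\langle F,F'\rangle=\tfrac12\sum_e\nu(c_eF_eF'_e).$$
The form is *closed* if, for almost every $\eta$, its sum along every cycle of allowed exchanges starting at $\eta$ is zero. On $\{c_e>0\}$ define
$$\ell^\xi_e=(\xi\cdot e)(\eta_0-\eta_e),\qquad(df)_e=\sum_x\nabla_e\tau_xf.$$
Let $\mathcal X$ be the closure of $\{df:f\text{ local}\}$, and let $\mathsf P$ be the orthogonal projection onto $\mathcal X^\perp$. Then (1.1) says that
$$\chi(r)\,\xi'\cdot D(r)\xi=\langle\ell^{\xi'},\mathsf P\ell^\xi\rangle.\tag{3.1}$$

**Proposition 3.1.** *Every closed form lies in $\ell^\xi+\mathcal X$ for some $\xi\in\mathbb R^d$.*

*Proof.* Constants may depend on $r$ and on the form $F$.

**Step 1: integrating $F$.** Almost every $\eta$ contains infinitely many filled translates of $K$. It is therefore connected to every configuration $\eta'$ obtained by permuting finitely many sites. Let $\Phi(\eta,\eta')$ be the sum of $F$ along any connecting path, and put $\Phi_{xy}(\eta)=\Phi(\eta,\eta^{xy})$. Lemma 2.1, the permutation invariance of $\nu$ and Minkowski's inequality give
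$$\|\mathbf 1_{M_z}\Phi_{xy}\|_2\le C(1+|x-z|+|y-z|),\qquad x,y\notin z+K.\tag{3.2}$$
Choose disjoint cubes $z_j+K$ that avoid $x,y$, with $|z_j-x|\le Cj$. Decomposing according to the first filled one gives
$$\|\Phi_{xy}\|_1\le C\sum_{j\ge1}(1-r^k)^{(j-1)/2}(j+|x-y|)\le C(1+|x-y|).\tag{3.3}$$

**Step 2: a local potential.** Let $\Lambda=\{1,\dots,n\}^d$ and $\Lambda'=\{1,\dots,2n\}^d$. Let $z=(4n,0,\dots,0)$ and $E_z=\nu(\cdot\mid M_z)$. Define $U$ on $\{0,1\}^{\Lambda'}$ by
$$U(\zeta')-U(\zeta)=E_z\big[\Phi(\zeta\omega,\zeta'\omega)\big]$$
whenever $\zeta,\zeta'$ have equally many particles. Here $\omega$ is the configuration outside $\Lambda'$. The definition is consistent because $\Phi$ is additive. Normalize $U$ to have mean zero for each particle number, and put $f=\nu(U\mid\mathcal F_\Lambda)$, where $\mathcal F_\Lambda$ is generated by the sites in $\Lambda$.

We have $\nabla_{xy}U=E_z[\Phi_{xy}\mid\mathcal F_{\Lambda'}]$ for $x,y\in\Lambda'$, and $\nabla_{xy}f=E_z[\Phi_{xy}\mid\mathcal F_\Lambda]$ for $x,y\in\Lambda$. By (3.2) and (3.3),
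$$\|\nabla_{xy}U\|_2\le Cn,\qquad\|\nabla_{xy}f\|_2\le Cn,\qquad\|\nabla_{xy}f\|_1\le C(1+|x-y|).\tag{3.4}$$
The Bernoulli–Laplace spectral gap [DS] states that $\operatorname{Var}U\le(2|\Lambda'|)^{-1}\sum_{\{x,y\}}E(\nabla_{xy}U)^2$ under the uniform law with any fixed particle number. Hence $\|U\|_2^2\le Cn^{d+2}$.

For $x\in\Lambda$ let $\partial_xf=f|_{\eta_x=1}-f|_{\eta_x=0}$. For $y\in\Lambda'\setminus\Lambda$,
$$\chi(r)\,\partial_xf=\nu\Big[(\eta_y-r)U-\tfrac12(\eta_x-\eta_y)\nabla_{xy}U\ \Big|\ \mathcal F_{\Lambda\setminus\{x\}}\Big].$$
Average over $y$. The average of $\eta_y-r$ has conditional variance $O(n^{-d})$, so Cauchy–Schwarz gives
$$\|\partial_xf\|_2\le Cn.\tag{3.5}$$
Put $\lambda_x=\nu(\partial_xf)$. Since $\nu[(\eta_x-\eta_y)\nabla_{xy}f]=-2\chi(r)(\lambda_x-\lambda_y)$, (3.4) gives
$$|\lambda_x-\lambda_y|\le C(1+|x-y|).\tag{3.6}$$

**Step 3: $\partial_xf$ is asymptotically constant.** We claim that for every sequence $x_n\in\Lambda$,
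$$n^{-1}\tau_{-x_n}(\partial_{x_n}f-\lambda_{x_n})\to0\quad\text{weakly in }L^2.\tag{3.7}$$
The sequence is bounded by (3.5). Along a subsequence it converges weakly, and $\Lambda-x_n$ converges to an infinite set $V$. The weak limit has mean zero and depends only on the sites in $V\setminus\{0\}$. By the $L^1$ bound in (3.4), it is invariant under transpositions of those sites. The Hewitt–Savage zero-one law shows that it vanishes.

**Step 4: the limit.** On $\{c_e>0\}$,
$$n^{-d}(df)_e=n^{-d}\sum_x\tau_{-x}\nabla_{x,x+e}f.$$
There are three kinds of nonzero terms.

The terms with $S_{(x,e)}\subset\Lambda$ contribute $n^{-d}\sum\tau_{-x}E_z[\tau_xF_e\mid\mathcal F_\Lambda]$. This converges to $F_e$ in $L^2$. Indeed, the convergence is clear for local functions, and these operators are uniformly bounded on $L^2$.

There are $O(n^{d-1})$ other terms with $x,x+e\in\Lambda$. By (3.4), their contribution is bounded in $L^2$ and tends to zero in $L^1$. It therefore tends to zero weakly.

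In the remaining $O(n^{d-1})$ terms, exactly one endpoint is in $\Lambda$. Then $\nabla_{x,x+e}f$ equals $(\eta_{x+e}-\eta_x)\partial_xf$ or $(\eta_x-\eta_{x+e})\partial_{x+e}f$. By (3.7), their contribution is $\xi^n_e(\eta_0-\eta_e)$ plus a weakly vanishing error, where for $v\in\mathbb Z^d$
$$\xi^n_v=n^{-d}\Big(\sum_{x\in\Lambda,\ x-v\notin\Lambda}\lambda_x-\sum_{x\in\Lambda,\ x+v\notin\Lambda}\lambda_x\Big)=n^{-d}\sum_{x,\,x+v\in\Lambda}(\lambda_x-\lambda_{x+v}).$$
By (3.6), $\xi_v^n$ is bounded and $\xi^n_{v+v'}=\xi^n_v+\xi^n_{v'}+O(1/n)$. So along a subsequence $\xi^n_v\to-\xi\cdot v$ for some $\xi\in\mathbb R^d$.

Thus $n^{-d}df\to F-\ell^\xi$ weakly. The subspace $\mathcal X$ is weakly closed. ∎

## 4. Entropy estimates

Let $H$ denote Shannon entropy, and let $\mathsf s(r)=-r\log r-(1-r)\log(1-r)$.

A sequence of path events $A_N$, indexed by an infinite set of integers, is *admissible* if
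$$\kappa_N:=-\log P^N(A_N)=o(N^d).$$
We write $\mu_t$ for the law of $\eta(t)$ under $P^N(\cdot\mid A_N)$, and $H_\Lambda(t)$ for the entropy of its marginal on $\Lambda$.

Let $\Psi_t(\eta)$ be Lipschitz in $t$. The associated exponential martingale has mean one, so its conditional mean given $A_N$ is at most $e^{\kappa_N}$. By Jensen's inequality,
$$\mu_t(\Psi_t)-\mu_s(\Psi_s)\le\kappa_N+\int_s^t\mu_\tau\Big(\partial_\tau\Psi_\tau+N^2\sum_bc_b\big(e^{\nabla_b\Psi_\tau}-1\big)\Big)d\tau.\tag{4.1}$$
If $|\nabla_b\Psi|\le C/N$ for all $b$, apply this to $\pm\lambda\Psi$ and let $\lambda\to0$ after $N\to\infty$. This gives
$$\mu_t(\Psi_t)-\mu_s(\Psi_s)-\int_s^t\mu_\tau\big(\partial_\tau\Psi_\tau+N^2\mathcal L\Psi_\tau\big)\,d\tau=o(N^d).\tag{4.2}$$

We will also apply (4.1) to logarithms of marginals of $\mu_t$. For fixed $N$, $\mu_t$ is Lipschitz in $t$. We may assume it is strictly positive: (4.1) is preserved by mixing $\mu_t$ with the stationary uniform law, and the mixing weight can then be sent to zero. For such test functions, $\mu_t(\partial_t\Psi_t)=0$.

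Since $\sum_\eta c_b(\eta)\big(\sqrt{\mu(\eta)\mu(\eta^b)}-\mu(\eta)\big)=-\frac12I_b(\mu)$, the choice $\Psi_t=\frac12\log\mu_t$ gives
$$N^2\int_0^T\sum_bI_b(\mu_t)\,dt\le N^d\log2+2\kappa_N.\tag{4.3}$$

**Lemma 4.1 (local second law).** *For a lattice cube $\Lambda$ of side $L$ and $s<t$,*
$$H_\Lambda(t)\ge H_\Lambda(s)-CL^{d-1}\big(1+N\sqrt{t-s}\big)-4\kappa_N.$$

*Proof.* Let $n=\lceil N\sqrt{t-s}\rceil$. If $n>L$ the claim is trivial, so assume $n\le L$. Let $\Lambda_0=\Lambda$. Obtain $\Lambda_{j+1}$ from $\Lambda_j$ by adding a fixed number of layers, larger than the diameter of every $S_b$. Let $p_j$ be the marginal on $\Lambda_j$ at the current time. For $0\le j<n$ put
$$w_j=\frac{2(n-j)-1}{n^2},\qquad W_j=\sum_{j<i<n}w_i=\frac{(n-1-j)^2}{n^2}.$$
The $w_j$ sum to one. We use (4.1) with $\Psi=\frac14\sum_jw_j\log p_j$.

Fix $b$ and set $r_j=p_j(\eta^b|_{\Lambda_j})/p_j(\eta|_{\Lambda_j})$. If $S_b\subset\Lambda_i$, then $\mu[c_b(\sqrt{r_i}-1)]=-\frac12I_b(p_i)$. By convexity, a bond with $S_b\subset\Lambda_0$ therefore contributes at most zero in (4.1). A bond with $S_b\cap\Lambda_{n-1}=\emptyset$ contributes zero.

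At most $CnL^{d-1}$ bonds remain. For such a bond let $j$ be the first index with $S_b\cap\Lambda_j\ne\emptyset$, so that $S_b\subset\Lambda_{j+1}$. Write $q=p_{j+1}$, $I=I_b(q)$, $r=r_j$ and $\theta=w_j/2\le\frac12$. By convexity,
$$e^{\nabla_b\Psi}-1\le\tfrac12(r^\theta-1)+\tfrac12\sum_{j<i<n}w_i(\sqrt{r_i}-1).$$
After multiplication by $c_b$, the second term has expectation at most $-\frac14W_jI$.

For the first term, pair each configuration $\zeta$ on $\Lambda_{j+1}$ that has $r>1$ with $\zeta^b$. Write $q=q(\zeta)$ and $q'=q(\zeta^b)$. Then
$$\begin{aligned}q(r^\theta-1)+q'(r^{-\theta}-1)&=(q-q')(1-r^{-\theta})+q\,r^\theta(1-r^{-\theta})^2\\&\le2\theta\sqrt q\,\big|\sqrt q-\sqrt{q'}\big|\log r+C\theta^2qr.\end{aligned}$$
We have $\mu(r)\le4$, because $\eta^b|_{\Lambda_j}$ is obtained from $\eta|_{\Lambda_j}$ by flipping one of at most four sets of sites. Also $\log^2r\le Cr$ for $r>1$. Cauchy–Schwarz now gives
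$$\mu\big[c_b(e^{\nabla_b\Psi}-1)\big]\le Cw_j\sqrt I+Cw_j^2-\tfrac14W_jI\le Cn^{-2}.$$
For $j\le n-2$, the last step uses $w_j^2/W_j\le9n^{-2}$. For $j=n-1$ it uses $w_j=n^{-2}$ and $I\le C$.

Thus (4.1) yields
$$\sum_jw_j\big(H_{\Lambda_j}(s)-H_{\Lambda_j}(t)\big)\le4\kappa_N+CN^2(t-s)L^{d-1}/n.$$
Finally, $0\le H_{\Lambda_j}-H_\Lambda\le CnL^{d-1}$. ∎

**Lemma 4.2 (nearly exchangeable laws).** *For every $\gamma>0$ there is $\alpha>0$ with the following property. If $n$ is large and a law $p$ on $\{0,1\}^n$ satisfies*
$$n^{-2}\sum_{x,y}\sum_\eta|p(\eta^{xy})-p(\eta)|\le\alpha,$$
*then $H(p)/n\ge p[\mathsf s(\bar\eta)]-\gamma$, where $\bar\eta=n^{-1}\sum_x\eta_x$.*

*Proof.* Let $S$ be a uniformly random set of $l$ sites. The chain rule over $\lfloor n/l\rfloor$ disjoint random such sets gives
$$H(p)\ge\lfloor n/l\rfloor\,E_S\,H_p(\eta_S\mid\eta_{S^c}).$$
Let $p_S$ be the average of $p$ over all permutations of $S$. Each permutation is a product of at most $l$ transpositions, so $E_S\|p-p_S\|_1\le2l^3\alpha$.

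The laws $p$ and $p_S$ have the same marginal on $S^c$. Hence $\|p-p_S\|_1$ is the mean distance between their conditional laws on $\{0,1\}^S$. Entropy is uniformly continuous on laws on $\{0,1\}^l$. So replacing $p$ by $p_S$ in the conditional entropy causes an average error that tends to zero with $\alpha$, for fixed $l$ and uniformly in $n$.

Under $p_S$, given $\eta_{S^c}$ and the particle number $|\eta_S|$, the configuration $\eta_S$ is uniform. Therefore
$$H_{p_S}(\eta_S\mid\eta_{S^c})\ge p\Big[\log\binom l{|\eta_S|}\Big]\ge l\,p\big[\mathsf s(|\eta_S|/l)\big]-\log(l+1).$$
Given $\eta$, the variable $|\eta_S|/l$ has mean $\bar\eta$ and variance at most $1/l$. Choose $l$ large, then $\alpha$ small, then $n$ large. ∎

## 5. The limit

A *refinement* of an admissible sequence is an admissible sequence of subevents, possibly along a subsequence. Sections 5–7 prove the following.

**Proposition 5.1.** *Every admissible sequence has a refinement for which there is a solution $\rho$ of (1.2) such that, for all $t\in[0,T]$, continuous $G$ and local $\varphi$,*
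$$N^{-d}\sum_xG(x/N)\,\mu_t(\tau_x\varphi)\to\int G(u)\,\nu_{\rho(t,u)}(\varphi)\,du.\tag{5.1}$$

### 5.1 Removing macroscopic randomness

Let $\pi_t(G)=N^{-d}\sum_xG(x/N)\eta_x(t)$. We identify a cube $B\subset\mathbb T^d$ with the lattice set $\{x:x/N\in B\}$.

**Lemma 5.2.** *Every admissible sequence has a refinement with the following properties, for some weakly continuous $\rho$ with $\rho(0,\cdot)=\rho_0$.*

1. *Under every further refinement, $\pi_t\to\rho(t,u)\,du$ in probability for every $t$.*
2. *Under every further refinement, $N^{-d}H_B(t)$ converges for every rational $t$ and every cube $B$. The limit does not depend on that refinement.*
3. *$\lim N^{-d}H_B(0)\ge\int_B\mathsf s(\rho_0)$.*

*Proof.* Let $p_{t,B}$ be the law of $\eta(t)|_B$ under the unconditioned measure $P^N$, and put
$$Z_{t,B}=-N^{-d}\log p_{t,B}(\eta(t)|_B)\ge0.$$
By counting, $P^N(Z_{t,B}>2)\le e^{-N^d}$. Enumerate the variables $Z_{t,B}$ and $\pi_t(G)$, with $t$ and $B$ rational and $G$ in a countable dense set of smooth functions.

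For fixed $j$, discard the event that one of the $Z$'s among the first $j$ variables exceeds $2$. Split the rest of $A_N$ into a bounded number of cells on which the first $j$ variables vary by at most $1/j$. Keep the most probable cell. Now let $j\to\infty$ slowly with $N$, and pass to a subsequence. We obtain a refinement on which each of the variables converges uniformly to a constant. This remains true under all further refinements.

Under any of them, the law of $\eta(t)|_B$ is at most $e^{\kappa_N}p_{t,B}$. So $N^dE[Z_{t,B}]-H_B(t)$, which is a relative entropy, lies in $[0,\kappa_N]$. This proves 2 for rational cubes. It extends to all cubes because each site changes the entropy by at most $\log2$.

For $b=(x,e)$ and $\Psi=N^d\pi(G)$,
$$\nabla_b\Psi=\big(G(\tfrac{x+e}N)-G(\tfrac xN)\big)\nabla_b\eta_{x+e}.\tag{5.2}$$
Hence (4.2), (1.4) and (4.3) give, for smooth $G$ and every admissible sequence,
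$$\limsup_N|E\pi_t(G)-E\pi_s(G)|\le C_G|t-s|^{1/2}.$$
So $E\pi_t$ converges for all $t$ to a weakly continuous limit $\rho(t,u)\,du$, the same for all further refinements. The convergence holds in probability, since otherwise we could refine by a one-sided deviation event.

Finally, $\mu_0$ has relative entropy at most $\kappa_N$ with respect to the product measure $\nu^N$. Superadditivity of relative entropy and Pinsker's inequality give $\sum_x|\mu_0(\eta_x)-\nu^N(\eta_x)|=o(N^d)$. The same entropy bound gives $H_B(0)\ge\sum_{x\in B}\mathsf s(\mu_0(\eta_x))-\kappa_N$. This proves $\rho(0,\cdot)=\rho_0$ and 3. ∎

We fix this refinement from now on.

### 5.2 Local states and forces

For $\Psi(t,u,\eta)$ continuous in $(t,u)$ and local in $\eta$, put
$$\Pi^N(\Psi)=\int_0^TN^{-d}\sum_x\mu_t\big[\tau_x\Psi(t,x/N,\cdot)\big]\,dt.$$
Along a subsequence, $\Pi^N\to\Pi=dt\,du\,\mu_{t,u}(d\eta)$. Almost every $\mu_{t,u}$ is translation invariant with density $\rho(t,u)$. By (4.3) we may also assume that
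$$g^N(t,u):=N\sum_eI_{(\lfloor Nu\rfloor,e)}(\mu_t)^{1/2}\to g(t,u)\quad\text{weakly in }L^2.$$

By (1.4) and (4.3),
$$|N\,\Pi^N(c_b\nabla_b\Psi)|^2\le C\,\Pi^N\big[c_b\big(\Psi(\eta)^2+\Psi(\eta^b)^2\big)\big].$$
In particular, $c_b\Pi$ is invariant under $\eta\mapsto\eta^b$. After a further extraction, the Riesz representation theorem gives $F_b\in L^2(c_b\Pi)$ with
$$N\,\Pi^N(c_b\nabla_b\Psi)\to\Pi(c_b\Psi F_b).\tag{5.3}$$
It follows from (5.3) that $F_b(\eta^b)=-F_b(\eta)$ and $F_{(x,e)}=\tau_xF_e$. We set $F_b=0$ where $c_b=0$.

We need four consequences of (5.3). Below, $G(t,u)$ is smooth and compactly supported in $(0,T)\times\mathbb T^d$.

**Conservation.** By (4.2) and (5.2),
$$\partial_t\rho+\operatorname{div}J=0,\qquad J=-\tfrac12\sum_ee\;\mu_{t,u}\big[c_e(\eta_0-\eta_e)F_e\big]\in L^2.\tag{5.4}$$

**Orthogonality.** Apply (4.2) to $N^{-1}\sum_xG(t,x/N)\tau_xf$, with $f$ local. This gives $N\Pi^N(G\mathcal Lf)\to0$, so $\sum_b\mu_{t,u}(c_bfF_b)=0$. By antisymmetry and translation invariance,
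$$\sum_e\mu_{t,u}\big[c_e\,(df)_e\,F_e\big]=0.\tag{5.5}$$

**Cycles.** Let $\zeta_0,\dots,\zeta_n=\zeta_0$ be a cycle of configurations on a finite set $\Lambda$, made of allowed exchanges along bonds $b_j$ with $S_{b_j}\subset\Lambda$. Summing (2.2) and using (5.3) gives
$$\sum_j\mu_{t,u}\big(\mathbf 1_{\zeta_j}F_{b_j}\big)=0.\tag{5.6}$$

**Cluster density.** Let $a(t,u)=\mu_{t,u}(M_0)$. Test (2.3) against $NG$ and sum by parts. For each unit lattice vector $v$ we get
$$v\cdot\nabla a=\sum_b\mu_{t,u}\big(c_b\varphi^v_bF_b\big).\tag{5.7}$$
In particular, $a\in L^2_tH^1_u$.

By countability, (5.5)–(5.7) hold simultaneously at almost every $(t,u)$.

### 5.3 The entropy deficit

Let $B_\varepsilon(u)$ be the cube of side $\varepsilon<\frac12$ centred at $u$. A superscript $\varepsilon$ denotes the average over this cube. Define
$$h_\varepsilon(t,u)=\liminf_N(\varepsilon N)^{-d}H_{B_\varepsilon(u)}(t),\qquad X_\varepsilon=\mathsf s(\rho^\varepsilon)-h_\varepsilon.$$
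Subadditivity and concavity of entropy give $X_\varepsilon\ge0$. The function $h_\varepsilon$ is Lipschitz in $u$, uniformly in $t$. By Lemma 4.1,
$$h_\varepsilon(t,u)\ge h_\varepsilon(s,u)-C\sqrt{t-s}/\varepsilon,\qquad s<t.\tag{5.8}$$
For $\gamma>0$ put $A=C^2/(4\gamma)$ and $\tilde h(t,u)=\sup_{s\le t}\{h_\varepsilon(s,u)-A(t-s)/\varepsilon^2\}$. Then
$$0\le\tilde h-h_\varepsilon\le\gamma,\qquad t\mapsto\tilde h+At/\varepsilon^2\ \text{ is nondecreasing}.\tag{5.9}$$
Thus $h_\varepsilon(\cdot,u)$ is a uniform limit of functions of bounded variation. In particular it has at most countably many discontinuities.

**Lemma 5.3.** *(a) For local $\varphi$ and every $(t,u)$, with $B=B_\varepsilon(u)$,*
$$\limsup_N\Big|(\varepsilon N)^{-d}\sum_{x\in B}\mu_t(\tau_x\varphi)-\nu_{\rho^\varepsilon(t,u)}(\varphi)\Big|\le C_\varphi\sqrt{X_\varepsilon(t,u)}.$$
*Consequently $|(\mu_{t,\cdot}(\varphi))^\varepsilon-\nu_{\rho^\varepsilon}(\varphi)|\le C_\varphi\sqrt{X_\varepsilon}$ almost everywhere.*

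*(b) For every $\gamma>0$ there is $C_\gamma$, independent of $\varepsilon$, such that*
$$a^\varepsilon\le C_\gamma\,\varepsilon g^\varepsilon\quad\text{almost everywhere on }\{X_\varepsilon>\gamma\}.$$

*Proof.* (a) Let $r=\rho^\varepsilon(t,u)$. If $r\in\{0,1\}$ the left side is zero. Otherwise, the relative entropy per site of $\mu_t|_B$ with respect to $\nu_r$ has upper limit $X_\varepsilon(t,u)$.

Tile $B$, up to a boundary layer, by translates of a cube containing the support of $\varphi$. Relative entropy with respect to $\nu_r$ is superadditive over the tiles. Apply Pinsker's inequality in each tile, then Cauchy–Schwarz, and average over the offsets of the tiling. This gives the first assertion. The second follows by taking weak limits in $t$.

(b) Fix $u$. Let $t<T$ be a continuity point of $h_\varepsilon(\cdot,u)$ with $X_\varepsilon(t,u)>\gamma$. Take $\alpha$ from Lemma 4.2. For $z\in B$ put $V_z=B\setminus(z+K)$ and
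$$R_z=|V_z|^{-2}\sum_{x,y\in V_z}\ \sum_{\eta\in M_z}|\mu_t(\eta^{xy})-\mu_t(\eta)|.$$
We claim that for all large $N$ and all $z\in B$,
$$\mu_t(M_z)\le R_z/\alpha+1/N.\tag{5.10}$$

Suppose this fails at $z=z_N$ along a subsequence. Then $A_N\cap\{\eta(t)\in M_{z_N}\}$ is a refinement. Under it, the law of $\eta(t)$ on $V_{z_N}$ satisfies the hypothesis of Lemma 4.2. By Lemma 5.2(1), its entropy per site is at least $\mathsf s(\rho^\varepsilon(t,u))-\gamma-o(1)$. Apply Lemma 4.1 to this refinement, and then Lemma 5.2(2). For rational $t'>t$ we obtain
$$h_\varepsilon(t',u)\ge\mathsf s(\rho^\varepsilon(t,u))-\gamma-C\sqrt{t'-t}/\varepsilon.$$
Letting $t'\downarrow t$ gives $X_\varepsilon(t,u)\le\gamma$, a contradiction. This proves (5.10).

Now use (2.1) with the path $z\to x\to y$ that changes one coordinate after another. For independent uniform $z,x,y\in B$, each vertex is visited $O((\varepsilon N)^{1-d})$ times on average. So for any fixed cube $B'$ containing $B$ in its interior, and all large $N$,
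$$(\varepsilon N)^{-d}\sum_{z\in B}\mu_t(M_z)\le C\alpha^{-1}\varepsilon^{1-d}\int_{B'}g^N(t,u')\,du'+o(1).$$
The positive part of the error is bounded, so we may take weak limits on the set of such $t$. Finally let $B'\downarrow B$. ∎

### 5.4 The Bernoulli phase

Define the *active density* $w=\rho\,\mathbf 1_{\{a>0\}}$.

**Proposition 5.4.** *We have $a=w^k$ almost everywhere, so $w\vee\delta\in L^2_tH^1_u$ for all $\delta>0$. Almost everywhere on $\{w>0\}$ we have $\mu_{t,u}=\nu_{w(t,u)}$ and $J=-D(w)\nabla w$. Moreover,*
$$\iint_{\{w>0\}}\frac{\nabla w\cdot D(w)\nabla w}{w}<\infty.\tag{5.11}$$

*Proof.* Let $\varepsilon\to0$ along a sequence. Consider a typical point $(t,u)$ at which $u$ is a Lebesgue point of $g(t,\cdot)$ and of every $\mu_{t,\cdot}(\varphi)$. If $a(t,u)>0$, Lemma 5.3(b) forces $X_\varepsilon(t,u)\to0$. Lemma 5.3(a) then gives $\mu_{t,u}=\nu_{\rho(t,u)}$. Hence $a=w^k$.

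On $\{w=1\}$ we have $F=0$ by antisymmetry, so $J=0$. Also $\nabla w=0$ almost everywhere on this set.

Suppose $r=w(t,u)\in(0,1)$. The measure $\nu_r$ is permutation invariant, and a cycle on $\Lambda$ extends to every larger set with any fixed configuration outside $\Lambda$. So (5.6) says that the sum of $F$ along the cycle integrates to zero on every cylinder contained in $\{\eta|_\Lambda=\zeta_0\}$. Thus $F$ is closed. Proposition 3.1 and (5.5) give $F=\mathsf P\ell^\xi$ for some $\xi$. By (3.1) and (5.4),
$$J=-\chi(r)D(r)\xi,\qquad\langle F,F\rangle=\chi(r)\,\xi\cdot D(r)\xi.\tag{5.12}$$

To identify $\xi$, view the right side of (5.7) as a continuous linear functional of the form. Suppose a form agrees with $\nabla_bf$, for some local $f$, on the finitely many bonds involved. By (2.3) and reversibility, the value of the functional is then $\nu_r[f(\mathbf 1_{M_v}-\mathbf 1_{M_0})]$.

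For the form $df_0$, take $f=\sum_{|x|\le n}\tau_xf_0$ with $n$ large. The value is zero by translation invariance. For $\ell^\xi$, take $f=\sum_{|x|\le n}(\xi\cdot x)\eta_x$. The value is $kr^{k-1}\chi(r)\,\xi\cdot v$.

Therefore $\nabla a=kw^{k-1}\chi(w)\xi$, that is, $\nabla w=\chi(w)\xi$. Insert this in (5.12). The bound (5.11) follows because $\langle F,F\rangle$ is integrable in $(t,u)$. ∎

## 6. No mass leaves the Bernoulli phase

On $\{w=0\}$ we know only that $J\in L^2$. This is enough.

**Proposition 6.1.** *$w=\rho$ almost everywhere.*

*Proof.* Let $\beta\ge0$ be smooth on $[0,1]$ and zero on $[0,\delta]$. We show that for almost every $\tau$,
$$\int\beta(w(\tau,u))\,du\ge\int\beta(\rho_0)\,du-\int_0^\tau\!\!\int\beta''(w)\,\nabla w\cdot D(w)\nabla w.\tag{6.1}$$
In Steps 1–4, constants may depend on $\beta$ but not on $\varepsilon$. Norms are over $[0,T]\times\mathbb T^d$.

**Step 1: a cutoff in the entropy deficit.** Lemma 5.3(a) gives $|a^\varepsilon-(\rho^\varepsilon)^k|\le C\sqrt{X_\varepsilon}$. Choose $\gamma>0$ so small that, almost everywhere,
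$$\rho^\varepsilon\ge\delta\ \text{ and }\ X_\varepsilon\le6\gamma\quad\Longrightarrow\quad a^\varepsilon\ge\delta^k/2.\tag{6.2}$$
Take $\tilde h$ as in (5.9), and a smooth $\tilde{\mathsf s}$ with $|\tilde{\mathsf s}-\mathsf s|\le\gamma$. Put $Y=\tilde{\mathsf s}(\rho^\varepsilon)-\tilde h$, so that $|Y-X_\varepsilon|\le2\gamma$. Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,3\gamma]$ and to $0$ on $[4\gamma,\infty)$. Then $\vartheta(Y)=1$ if $X_\varepsilon\le\gamma$, and $\vartheta(Y)=0$ if $X_\varepsilon>6\gamma$.

**Step 2: the transition set is small.** Let $\mathcal T_\varepsilon=\{\rho^\varepsilon\ge\delta,\ \vartheta'(Y)\ne0\}$. On this set $\gamma<X_\varepsilon\le6\gamma$. By (6.2) and Lemma 5.3(b), $\varepsilon g^\varepsilon\ge c>0$ there. Since $g^\varepsilon\to g$ in $L^2$,
$$|\mathcal T_\varepsilon|\le c^{-2}\varepsilon^2\iint_{\{g^\varepsilon\ge c/\varepsilon\}}(g^\varepsilon)^2=o(\varepsilon^2).\tag{6.3}$$

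**Step 3: the cutoff selects the Bernoulli phase.** We claim that for $\phi\in\{\beta,\beta'\}$,
$$\|\phi(\rho^\varepsilon)\vartheta(Y)-\phi(w)\|_2\le C\varepsilon.\tag{6.4}$$
Let $\omega_\varepsilon(t,u)$ be the average of $|a(t,\cdot)-a(t,u)|$ over $B_\varepsilon(u)$. Since $a\in L^2_tH^1_u$, we have $\|\omega_\varepsilon\|_2\le C\varepsilon$. It suffices to bound the function in (6.4) pointwise by $C(\omega_\varepsilon+\varepsilon g^\varepsilon)$. That function is bounded, so we may assume that $\omega_\varepsilon+\varepsilon g^\varepsilon$ is below a small constant.

If $a(t,u)\le\delta^k/4$, then $\phi(w)=0$ and $a^\varepsilon<\delta^k/2$. By (6.2), $\phi(\rho^\varepsilon)\vartheta(Y)=0$ as well.

If $a(t,u)>\delta^k/4$, then $a^\varepsilon\ge\delta^k/8>C_\gamma\varepsilon g^\varepsilon$. So $X_\varepsilon\le\gamma$ and $\vartheta(Y)=1$. Moreover, for almost every $u'$,
$$|\rho(t,u')-w(t,u)|\le C|a(t,u')-a(t,u)|.$$
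This follows from $\rho=a^{1/k}$ when $a(t,u')\ge\delta^k/8$, and it is trivial otherwise. Hence $|\rho^\varepsilon-w|\le C\omega_\varepsilon$, which proves (6.4).

**Step 4: differentiation in time.** By (5.4), $\partial_t\rho^\varepsilon=-\operatorname{div}J^\varepsilon$. We have $\varepsilon\|\operatorname{div}J^\varepsilon\|_2\le C\|J\|_2$. Since smooth fields are dense in $L^2$, it follows that
$$\varepsilon\|\operatorname{div}J^\varepsilon\|_2\to0.\tag{6.5}$$

For almost every $u$, (5.9) shows that $t\mapsto Y$ is the sum of an absolutely continuous function and a nonincreasing one. Because $\beta\ge0$ and $\vartheta'\le0$, the function $\Xi=\beta(\rho^\varepsilon)\vartheta(Y)$ is the sum of an absolutely continuous function and a nondecreasing one. Since $\partial_t\tilde h\ge-A\varepsilon^{-2}$,
$$\Xi(\tau,u)-\Xi(0,u)\ge-\int_0^\tau\beta'(\rho^\varepsilon)\vartheta(Y)\operatorname{div}J^\varepsilon\,dt-C\int_0^\tau\mathbf 1_{\mathcal T_\varepsilon}\big(|\operatorname{div}J^\varepsilon|+\varepsilon^{-2}\big)\,dt.$$

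Integrate in $u$ and let $\varepsilon\to0$. The last term vanishes by (6.3) and (6.5). In the first term on the right, (6.4) and (6.5) let us replace $\beta'(\rho^\varepsilon)\vartheta(Y)$ by $\beta'(w)\in L^2_tH^1_u$. After integration by parts, that term converges to
$$\int_0^\tau\!\!\int\beta''(w)\,\nabla w\cdot J=-\int_0^\tau\!\!\int\beta''(w)\,\nabla w\cdot D(w)\nabla w.$$
By (6.4), along a subsequence $\int\Xi(\tau,u)\,du\to\int\beta(w(\tau,u))\,du$ for almost every $\tau$. By Lemma 5.2(3),
$$X_\varepsilon(0,\cdot)\le\mathsf s(\rho_0^\varepsilon)-(\mathsf s\circ\rho_0)^\varepsilon\to0\quad\text{almost everywhere}.$$
So $\Xi(0,\cdot)\to\beta(\rho_0)$. This proves (6.1).

**Step 5: conservation of mass.** Choose $\beta$ so that $\beta''$ is supported in $[\delta,2\delta]$, with $0\le\beta''\le C/\delta$ and $\int\beta''=1$. Then $|\beta(r)-r|\le2\delta$. By (5.11), the last term of (6.1) tends to zero with $\delta$. Therefore, for almost every $\tau$,
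$$\int w(\tau,u)\,du\ge\int\rho_0\,du=\int\rho(\tau,u)\,du.$$
Since $w\le\rho$, the two functions are equal. ∎

On $\{\rho=0\}$, the measure $\mu_{t,u}$ is concentrated on the empty configuration, so $J=0$ there. Together with (5.4) and Proposition 5.4, this shows that **$\rho$ is a solution of (1.2)**.

## 7. Local equilibrium at every time

We now finish the proof of Proposition 5.1. We claim that for every $t\in[0,T]$,
$$\int X_\varepsilon(t,u)\,du\to0\quad\text{as }\varepsilon\to0.\tag{7.1}$$
For $t=0$ this was shown in Step 4 above. For $t>0$, fix $\gamma>0$ and let $\mathcal I=[t-\gamma^2\varepsilon^2,t]$. For $s\in\mathcal I$, (5.8) gives
$$X_\varepsilon(t,u)\le X_\varepsilon(s,u)+C\gamma+|\mathsf s(\rho^\varepsilon(t,u))-\mathsf s(\rho^\varepsilon(s,u))|.$$
The last term tends to zero in $L^1(du)$, uniformly in $s\in\mathcal I$, because
$$\|\rho^\varepsilon(t,\cdot)-\rho^\varepsilon(s,\cdot)\|_{L^2(\mathbb T^d)}\le C\gamma\|J\|_{L^2(\mathcal I\times\mathbb T^d)}\to0.$$

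If $X_\varepsilon(s,u)>\gamma$, then $\mathsf s(\rho^\varepsilon)>\gamma$, so $\rho^\varepsilon$ is bounded below in terms of $\gamma$. The same holds for $a^\varepsilon=(\rho^k)^\varepsilon\ge(\rho^\varepsilon)^k$. Lemma 5.3(b) then gives $\varepsilon g^\varepsilon\ge c_\gamma>0$. By Chebyshev's inequality, the proportion of such points in $\mathcal I\times\mathbb T^d$ is at most
$$C'_\gamma\int_{\mathcal I}\int g^2\to0.$$
Averaging over $s\in\mathcal I$ gives $\limsup_\varepsilon\int X_\varepsilon(t,u)\,du\le C\gamma$. This proves (7.1).

Now weight the first estimate of Lemma 5.3(a) by $G(u)$, integrate in $u$, and let $\varepsilon\to0$. Using (7.1) and the uniform continuity of $G$, we obtain (5.1). This proves Proposition 5.1. ∎

**Proof of Theorem 1.** Proposition 5.1, applied to the sure event, shows that a solution exists. It is unique by Proposition 8.1 below.

Suppose (1.3) fails. After possibly replacing $G$ by $-G$, the events on which the difference in (1.3) exceeds $\delta$ form an admissible sequence along a subsequence. Under every refinement, the expectation of that difference is at least $\delta$. This contradicts Proposition 5.1 and uniqueness.

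The last assertion follows from (1.3) and the entropy inequality
$$P'(A)\le\frac{\log2+H(P'\mid P^N)}{\log(1+1/P^N(A))},$$
because the relative entropy $H(P'\mid P^N)$ of the path laws equals that of the initial laws. ∎

## 8. Uniqueness

**Proposition 8.1.** *For any bounded, Borel, positive semidefinite matrix function $D$, equation (1.2) has at most one solution.*

*Proof.* **Step 1: a chain rule in time.** Let $\rho$ be a solution and put $J=-D(\rho)\nabla\rho\in L^2$. We show that for $\beta\in C^2[0,1]$, smooth $\psi$ and almost every $t$,
$$\int\psi\,\beta(\rho_t)=\int\psi\,\beta(\rho_0)+\int_0^t\!\!\int\big(\beta'(\rho)\nabla\psi+\psi\,\beta''(\rho)\nabla\rho\big)\cdot J.\tag{8.1}$$

First let $\beta$ be convex and zero near $0$, and let $\psi\ge0$. Then $\psi\beta'(\rho)\in L^2_tH^1_u$. For $t<0$ put $\rho_t=\rho_0$ and $J=0$. We have $\rho_t-\rho_{t-h}=-\operatorname{div}\int_{t-h}^tJ$, and by convexity
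$$\beta'(\rho_{t-h})(\rho_t-\rho_{t-h})\le\beta(\rho_t)-\beta(\rho_{t-h})\le\beta'(\rho_t)(\rho_t-\rho_{t-h}).$$
Multiply by $\psi/h$, integrate, and let $h\to0$. This gives the identity (8.1) between almost any two positive times. From time $0$, it gives (8.1) with "$\le$".

Take $\psi=1$ and approximate $r^2$ uniformly by such functions $\beta$. We get $\|\rho_t\|_2\le\|\rho_0\|_2$. With weak continuity, this gives $\rho_t\to\rho_0$ in $L^2$ as $t\to0$. So (8.1) holds with equality.

The identity also holds for affine $\beta$. The general case follows by linearity and dominated convergence, cutting off $\beta''$ near $0$.

**Step 2: a chain rule in space.** Let $\sigma=D^{1/2}$. For every bounded Borel vector function $\zeta$,
$$\operatorname{div}\int_0^{\rho}\sigma(r)\zeta(r)\,dr=\zeta(\rho)\cdot\sigma(\rho)\nabla\rho.\tag{8.2}$$
If $\zeta$ vanishes near $0$, this is the chain rule for a Lipschitz function of a scalar Sobolev function. The general case follows by dominated convergence, since $\sigma(\rho)\nabla\rho\in L^2$.

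**Step 3: doubling the space variable.** Let $\rho=\rho(t,u)$ and $\bar\rho=\bar\rho(t,v)$ be two solutions. Let $\psi\ge0$ be smooth, and let $\theta$ be smooth and convex. Put
$$\Theta(t)=\iint\psi(u-v)\,\theta(\rho-\bar\rho)\,du\,dv.$$
Then
$$\Theta'=-\iint\theta'\,\nabla\psi\cdot\big(D(\rho)\nabla\rho+D(\bar\rho)\nabla\bar\rho\big)-\iint\psi\,\theta''\big(|\sigma(\rho)\nabla\rho|^2+|\sigma(\bar\rho)\nabla\bar\rho|^2\big).$$
For polynomial $\theta$ and trigonometric polynomial $\psi$, this follows from (8.1) and the product rule. The general case follows by approximation.

For a bounded matrix function $W(r,s)$ define
$$[W]=\iint\nabla^2\psi(u-v):\int_0^{\rho}\!\!\int_0^{\bar\rho}\theta''(r-s)\,W(r,s)\,ds\,dr\ du\,dv.$$
Integrate by parts using (8.2). A function of $u$ alone, or of $v$ alone, integrates to zero against $\nabla^2\psi(u-v)$. So the first term of $\Theta'$ equals $-[D(r)]-[D(s)]$. The second term is at most
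$$-2\iint\psi\,\theta''\ \sigma(\rho)\nabla\rho\cdot\sigma(\bar\rho)\nabla\bar\rho=2[\sigma(r)\sigma(s)],$$
where we used (8.2) once in each variable. Since $\nabla^2\psi$ is symmetric,
$$\Theta'\le-\big[(\sigma(r)-\sigma(s))^2\big]\le C_\psi\int_0^1\!\!\int_0^1\theta''(r-s)\,|\sigma(r)-\sigma(s)|^2\,ds\,dr.$$

Let $\theta$ run through mollifications of $|\cdot|$. The right side tends to zero by continuity of translations in $L^2$. Then let $\psi$ tend to a Dirac mass. We obtain $\|\rho_t-\bar\rho_t\|_1\le\|\rho_0-\bar\rho_0\|_1=0$ for almost every $t$, and hence for every $t$ by weak continuity. ∎
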